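# Oscillatory Integral Decay and Sharp Maximal Estimates in All Dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Definitions and Background Information.

Fix $d\ge 3$. Let $\Psi$ be a smooth map from a domain in $\mathbf R^n$ into $\mathbf R^d$, let $\phi\ge 0$ be a cutoff function, and let $\sigma$ be the image of $\phi(u)\,du$ under $\Psi$. The Fourier transform of $\sigma$ is the oscillatory integral

$$\hat\sigma(\xi)=\int e^{-i\langle \xi,\Psi(u)\rangle}\phi(u)\,du. \tag{1.1}$$

The basic example is a hypersurface, so that $n=d-1$, written as a graph:

$$\Psi(u)=(u,\,1+S(u)),\qquad S(0)=0,\qquad \nabla S(0)=0. \tag{1.2}$$

In this case, a bound for (1.1) valid in all directions is a bound for the oscillatory integral with phase $S$ that is stable under linear perturbations. One of the main reasons for wanting such bounds is the maximal operator

$$M_\sigma f(x)=\sup_{t>0}\Big|\int f(x-ty)\,d\sigma(y)\Big|. \tag{1.3}$$

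We ask whether the decay of (1.1) determines the exponents $p$ for which $M_\sigma$ is bounded on $L^p(\mathbf R^d)$. Throughout, $p<\infty$ and $\|M_\sigma\|$ is the $L^p$ operator norm, computed on Schwartz functions.

**Definition 1.1.** Let $S\not\equiv0$ be real-analytic with $S(0)=0$. Its *growth index* $\delta(S)$ is the supremum of the $\delta$ for which $|S|^{-\delta}$ is integrable near the origin.

By resolution of singularities, integrability fails at $\delta=\delta(S)$, and each neighborhood of the origin meets $\{|S|<h\}$ in a set of measure at least $ch^{\delta(S)}$ for small $h$. When $\delta(S)<1$ it is also the oscillation index of $S$ (see [AGV], Ch. 7).

**Definition 1.2.** The measure $\sigma$ satisfies the *slab condition of order $\gamma$* with constant $A$ if, for all unit vectors $\theta$, all $c\in\mathbf R$ and all $h>0$,

$$\sigma\{y:|\langle\theta,y\rangle-c|\le h\}\le Ah^{\gamma}. \tag{1.4}$$

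The supremum of such $\gamma$ is the *slab index* $\gamma(\sigma)$.

For $0<\gamma<1$, the slab condition follows from the uniform decay estimate

$$|\hat\sigma(\xi)|\le A'|\xi|^{-\gamma}. \tag{1.5}$$

To see this, majorize the indicator of $[-1,1]$ by a Schwartz function with compactly supported Fourier transform. The left side of (1.4) is then at most $C\int_{|s|\le C}|\hat\sigma(s\theta/h)|\,ds$, which is $O(h^\gamma)$.

**Definition 1.3.** The map $\Psi$ satisfies the *hyperplane condition for $p$ at $u_0$* if $\operatorname{dist}(\Psi(u),H)^{-1/p}$ is integrable near $u_0$ for every affine hyperplane $H$ that contains $\Psi(u_0)$ and does not contain the origin.

**Definition 1.4.** A curve $\psi$ in $\mathbf R^d$ is *$B$-nondegenerate* on an interval if, on that interval,

$$|\psi^{(j)}|\le B\quad(1\le j\le N),\qquad |\det(\psi',\dots,\psi^{(d)})|\ge 1/B.$$

The integer $N>d$ depends only on $d$ and $p$, and is fixed in Section 3.

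## 2. Theorems and a little history.

For two-dimensional real-analytic phases, Karpushkin [K] proved that the decay of an oscillatory integral is stable under analytic perturbations. Greenblatt [G1] treated smooth perturbations in certain directions, and Ikromov, Kempe and Müller [IKM] treated linear perturbations of smooth phases. The last paper used this stability to determine the $L^p$ bounds for $M_\sigma$, for $p>2$, on finite type surfaces in $\mathbf R^3$ whose tangent planes miss the origin.

These arguments rest on adapted coordinates in two variables. In more variables, Varchenko [V] showed that the Newton polyhedron need not give the oscillation index in any coordinates, and that the index need not be stable.

Two conjectures describe what was expected for hypersurfaces in higher dimensions; see [IS] and the introduction of [IKM].

**Conjecture A** (Iosevich and Sawyer). For $p>2$, the hyperplane condition characterizes the boundedness of $M_\sigma$ on $L^p$.

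**Conjecture B** (Stein for $\gamma=1/2$, Iosevich and Sawyer for $\gamma<1/2$). If (1.5) holds with $0<\gamma\le1/2$, then $M_\sigma$ is bounded on $L^p$ for $p>1/\gamma$.

Oh [O] proved the case $\gamma=1/2$ of Conjecture B. Beyond this, the sharp results known to us for $d\ge4$ concern special classes of hypersurfaces: convex ones [IS], [ISS], those governed by their Newton polyhedra [G2], and those in $\mathbf R^4$ with vanishing Gaussian curvature [IT].

We prove both conjectures in every dimension in the range $p>2(d-1)$. The first is proved for real-analytic hypersurfaces and the second for smooth ones. No convexity, homogeneity or Newton nondegeneracy is assumed, and the results hold in every codimension.

**Theorem 2.1.** Let $\Psi$ be real-analytic near $u_0$, and suppose its image lies in no affine hyperplane.**a)** If $p>2(d-1)$ and the hyperplane condition for $p$ holds at $u_0$, then $M_\sigma$ is bounded on $L^p$ for every continuous $\phi\geq 0$ supported in a sufficiently small neighborhood of $u_0$.

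**b)** Conversely, if $p>1$, $\phi$ is continuous with $\phi(u_0)>0$, and $M_\sigma$ is bounded on $L^p$, then the hyperplane condition for $p$ holds at $u_0$.

In particular, consider a graph (1.2) with $S\not\equiv0$ real-analytic and $\phi(0)>0$. If $p>2(d-1)$ and $\phi$ has sufficiently small support, then

$$M_\sigma\text{ is bounded on }L^p(\mathbf R^d)\iff p>1/\delta(S). \tag{2.1}$$

The last statement follows from a) and b). Every hyperplane through $\Psi(0)$ other than the tangent one meets the graph transversally there, and the distance to the tangent hyperplane is $|S|$.

Thus the oscillation index gives the exact range of exponents whenever $\delta(S)\le 1/(2d-2)$. This is the analogue of the theorem of [IKM], with $1/\delta(S)$ in place of the height. For instance, it covers $S=G^k$ for every real-analytic $G\not\equiv 0$ vanishing at the origin and every $k\ge2(d-1)$.

Our second theorem concerns smooth surfaces, and its bound is uniform.

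**Theorem 2.2.** Let $0<\gamma\le1$ and $p>\max(1/\gamma,\,2(d-1))$. There is an integer $R=R(n,d,\gamma,p)$, and for each $A$ there is a constant $C$, such that the following holds. If $\Psi:[0,1]^n\to\mathbf R^d$ and $\phi:[0,1]^n\to[0,\infty)$ have $C^R$ norms at most $A$, and $\sigma$ satisfies the slab condition of order $\gamma$ with constant $A$, then

$$\|M_\sigma f\|_p\le C\|f\|_p. \tag{2.2}$$

Since (1.5) implies (1.4), a partition of unity shows that Conjecture B holds for all smooth hypersurfaces in $\mathbf R^d$ when $\gamma\le1/(2d-2)$. Moreover, any estimate (1.5) that is stable under a class of small $C^R$ perturbations gives an estimate (2.2) that is stable under the same class.

Our third theorem identifies the critical exponent.

**Theorem 2.3.** Let $\sigma$ be a smooth, nonnegative, compactly supported density on a smooth hypersurface. Suppose that no tangent hyperplane at a point of its support contains the origin. Let $p>2(d-1)$. Then $M_\sigma$ is bounded on $L^p$ if $p>1/\gamma(\sigma)$, and unbounded if $p<1/\gamma(\sigma)$.

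**Remark 1.** Conjectures A and B are stated for all $p>2$, and we do not settle the range $2<p\le2(d-1)$. The threshold comes from the local smoothing estimate of Ko, Lee and Oh [KLO] for nondegenerate curves. Our proofs work for any $p>d$ for which the uniform curve estimate (3.6) below holds. Better exponents for curves are obtained in [GMO]; we do not use them here.

**Remark 2.** Both upper bounds come from writing $\sigma$ as an average of measures on curves. Each curve is nondegenerate after a linear change of variables, but that change may move it to a large distance $|b|$ from the origin. This costs a factor $|b|^{1/p}$, and the hypothesis on $\sigma$ pays for it. Costs of this kind already appear in [IKM]. The work lies in finding curves that are nondegenerate everywhere and whose cost is not too large.

For real-analytic surfaces we find these curves by resolving all affine functions at once. The closest earlier idea is in [G3], where resolution of singularities and van der Corput's lemma of order $d$ give sharp Fourier decay for indices below $1/d$.

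For smooth surfaces we instead apply the Yomdin–Gromov parametrization repeatedly to the set where the curves degenerate. For another use of semialgebraic geometry in this subject, see [BGZZ].

## 3. Preliminary lemmas and the proof of Theorem 2.1.

For a finite signed measure $\mu$ with total variation $\|\mu\|$, let $M^1_\mu$ be defined as in (1.3) with $t$ restricted to $[1,2]$. We use two norms.

- For $\lambda\ge1$, $K_\lambda(\mu)$ is the $L^p$ norm of $M_\mu^1$ on functions with Fourier support in $\{\lambda/2\le|\xi|\le2\lambda\}$.
- For $\Lambda\ge0$, $K(\mu,\Lambda)$ is its norm on functions with Fourier support in $\{|\xi|\ge\Lambda\}$.

Both are subadditive in $\mu$. If $L$ is an invertible matrix, a change of variables gives

$$\|M_{L_*\mu}\|=\|M_\mu\|,\qquad K(L_*\mu,\Lambda)\le K(\mu,\Lambda/\|L^{-1}\|). \tag{3.1}$$

For a function $F$ on $\mathbf R^d\times[1,2]$, the fundamental theorem of calculus gives

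$$\big\|\sup_t|F|\big\|_{L^p(\mathbf R^d)}^p\lesssim \|F\|_p^p+\|F\|_p^{p-1}\|\partial_tF\|_p. \tag{3.2}$$

Suppose $\mu$ is supported in $\{|y|\le\beta\}$ and $\hat f$ in $\{|\xi|\le2\lambda\}$. Then (3.2) and Bernstein's inequality give

$$\|M^1_\mu f\|_p\lesssim(1+\lambda\beta)^{1/p}\|\mu\|\,\|f\|_p. \tag{3.3}$$

Applying (3.3) to $\nabla f$, we obtain the following for bounded maps $\Psi,\Psi'$ and a finite measure $\nu$ on their domain:

$$K_\lambda(\Psi_*\nu-\Psi'_*\nu)\lesssim\lambda^2\|\nu\|\sup|\Psi-\Psi'|. \tag{3.4}$$

We use the following result. Its uniformity in the curve is part of the formulation in Section 2 of [KLO].

**Theorem** ([KLO]). Let $p>4d-2$ and $\alpha<2/p$. There is an $N$, and for each $B$ a constant $C$, with the following property. Let $\psi$ be $B$-nondegenerate on $[-1,1]$ with $\psi(0)=0$, and let $a$ be supported in $(-1,1)$ with $\|a\|_{C^N}\le B$. If $\lambda\geq 1$ and $\hat f$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$, then

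$$\Big\|\int f(x-t\psi(s))a(s)\,ds\Big\|_{L^p(\mathbf R^d\times[1,2])}\le C\lambda^{-\alpha}\|f\|_p. \tag{3.5}$$

By van der Corput's lemma, (3.5) also holds with $p=2$ and $\alpha=1/d$. As in [KLO], interpolation shows that for each $p>2(d-1)$ there is an $\eta>0$ such that

$$\text{(3.5) holds with }\alpha=1/p+\eta. \tag{3.6}$$

From now on, in all upper bounds, we fix such $p$, $\eta$ and $N$. Decreasing $\eta$, we may assume that $d\eta<1-d/p$.

**Lemma 3.1.** Suppose $\mu$ is supported in $\{|y-b|\le A\}$, $\|\mu\|\le A$, and $K_\lambda(\mu)\le D\lambda^{-\eta'}$ for all $\lambda\ge2$ and some $\eta'>0$. Then

$$\|M_\mu\|\le C_{A,\eta'}\big(D+(1+|b|)^{1/p}\big).$$

**Proof.** Let $\Pi_{\le k}$ and $\Pi_k$ be the usual smooth Littlewood–Paley projections. For $t\in[2^k,2^{k+1}]$, write

$$f=\Pi_{\le-k}f+\sum_{j\ge1}\Pi_{j-k}f.$$

By scaling, the $j$th term contributes to $\|M_\mu f\|_p$ at most

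$$D2^{-j\eta'}\Big(\sum_k\|\Pi_{j-k}f\|_p^p\Big)^{1/p}\lesssim D2^{-j\eta'}\|f\|_p,$$

since $p\ge2$. These bounds are summable in $j$.

The contribution of $\Pi_{\le-k}f$ is at most a constant times

$$\sup_k\ \sup_{1\le r\le2}\int|f(x-2^kv)|\,(1+|v-rb|)^{-d-1}dv.$$

This operator has bounded norm on $L^\infty$. Let $Q$ be a centered box of volume $O(1+|b|)$ that contains the unit ball and $2b$. The kernel is bounded by $C\sum_{l\ge0}2^{-l(d+1)}\mathbf 1_{2^lQ}$. So the operator is dominated by $C(1+|b|)$ times the Hardy–Littlewood maximal operator over dilates of $Q$, and its weak $(1,1)$ norm is $O(1+|b|)$. Marcinkiewicz interpolation completes the proof. ∎

**Lemma 3.2.** Let $\psi$ and $a$ be as in (3.5), let $b\in\mathbf R^d$, and let $\mu$ be the image of $a(s)\,ds$ under $b+\psi$. Then

$$K(\mu,\Lambda)\le C_B(1+|b|)^{1/p}(1+\Lambda)^{-\eta},\qquad \|M_\mu\|\le C_B(1+|b|)^{1/p}.$$

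**Proof.** Let $f$ have frequency comparable to $\lambda$, and put $F(x,t)=\int f(x-ty)\,d\mu(y)$. The shift by $tb$ does not affect $L^p(\mathbf R^d\times[1,2])$ norms, so (3.6) gives

$$\|F\|_p\lesssim\lambda^{-1/p-\eta}\|f\|_p.$$

The derivative $\partial_tF$ is a sum of similar integrals of the functions $\partial_if$, with amplitudes $(b_i+\psi_i)a$. Its bound is therefore larger by a factor $O(\lambda(1+|b|))$. By (3.2),

$$K_\lambda(\mu)\lesssim(1+|b|)^{1/p}\lambda^{-\eta}.$$

Summing over dyadic $\lambda$, and using (3.3) for frequencies below 2, gives the first estimate. Lemma 3.1 gives the second. ∎

We also need polynomial dependence on $B$, and rough amplitudes.

**Lemma 3.3.** Let $B\geq 2$. Let $\psi$ be $B$-nondegenerate on an interval $J$ of length at most 1, with $|\psi|\le\beta$. Let $a:J\to[0,1]$ be such that each set $\{a>v\}$ is a union of at most $k$ intervals. Then the image $\mu$ of $a(s)\,ds$ under $\psi$ satisfies

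$$K(\mu,\Lambda)\le Ck\,B^{C_1}(1+\beta)^{1/p}(1+\Lambda)^{-\eta},$$

where $C$ and $C_1$ depend only on $d$ and $p$.

**Proof.** Since $a=\int_0^1\mathbf 1_{\{a>v\}}dv$, we may assume that $a$ is the indicator of an open interval.

Let $r_0=cB^{-d-1}$, with $c$ small. A Whitney partition of unity writes $a$ as a sum of bumps, each adapted to an interval $[s_0-r,s_0+r]\subset J$ with $r\le r_0$ dyadic. There are $O(1/r_0)$ bumps of size comparable to $r_0$, and $O(1)$ of each smaller size.

For one such interval, let $T$ be the matrix with columns $r^j\psi^{(j)}(s_0)$, $1\le j\le d$. Then $\|T^{-1}\|\lesssim B^dr^{-d}$. Put

$$\tilde\psi(s)=T^{-1}\big(\psi(s_0+rs)-\psi(s_0)\big).$$

The first $d$ derivatives of $\tilde\psi$ at $0$ are the standard basis vectors. Its derivatives of orders $d+1,\dots,N$ are $O(B^{d+1}r)$. So $\tilde\psi$ is $B_0$-nondegenerate for some $B_0$ independent of $B$.

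Apply (3.1) and Lemma 3.2 with $b=T^{-1}\psi(s_0)$. The bump contributes at most

$$Cr\,(1+B^dr^{-d}\beta)^{1/p}(1+\Lambda B^{-d}r^d)^{-\eta}\lesssim B^{2d}\,r^{1-d/p-d\eta}(1+\beta)^{1/p}(1+\Lambda)^{-\eta}.$$

The exponent of $r$ is positive, so we may sum over the bumps. ∎

We now turn to resolution of singularities. A *unit* is an analytic germ that does not vanish at the origin. For multi-indices, $a<a'$ means that $a_j\le a_j'$ for all $j$ and $a\ne a'$.

Let $V$ be a $k$-dimensional space of real-analytic germs at $u_0\in\mathbf R^n$, and let $g\ne0$ be another germ. Call an analytic map $\pi$, defined near $0\in\mathbf R^n$ with $\pi(0)=u_0$, *admissible for $(V,g)$* if the following three conditions hold.

1. The map $\pi$ is injective off a proper analytic subset.
2. The function $(g\circ\pi)\det\pi'$ is a monomial times a unit.
3. The space $V$ has a basis $v_1,\dots,v_k$, depending on $\pi$, such that each $v_i\circ\pi$ is $z^{a_i}$ times a unit, with $a_1<\dots<a_k$.

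**Lemma 3.4.** Assign to each admissible $\pi$ an arbitrary neighborhood $U_\pi$ of $0$. Then finitely many of the sets $\pi(U_\pi)$ cover a neighborhood of $u_0$.

**Proof.** We use Hironaka's theorem [H], [BM] in the following form. Given a nonzero ideal of analytic germs at $u_0$, there is a proper surjective analytic map $\nu$, from a manifold onto a neighborhood of $u_0$, that is an isomorphism off a proper analytic subset. The pulled-back ideal is locally principal, and in suitable local coordinates its generator times $\det\nu'$ is a monomial times a unit.

We induct on $k$. For $k=0$, apply this theorem to the ideal $(g)$ and use the compactness of $\nu^{-1}(u_0)$.

For $k\geq 1$, apply it to the ideal generated by $V$. Fix $y\in\nu^{-1}(u_0)$ and local coordinates at $y$. Since the ring of germs is local, the pulled-back ideal is generated at $y$ by $v_1\circ\nu$ for some $v_1\in V$. The quotients $(v\circ\nu)/(v_1\circ\nu)$, $v\in V$, are analytic at $y$. Those that vanish at $y$ form a space $V_y$ of dimension $k-1$. Put

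$$g_y=((gv_1)\circ\nu)\det\nu'.$$

Suppose $\pi_1$ is admissible for $(V_y,g_y)$. We claim that $\pi=\nu\circ\pi_1$ is admissible for $(V,g)$. Condition 1 is clear. Every factor of a monomial times a unit has the same form, so both $v_1\circ\pi$ and $(g\circ\pi)\det\pi'$ have this form. The basis of $V_y$ supplies $v_2,\dots,v_k$. Finally $a_1<a_2$, because the elements of $V_y$ vanish at $y$.

By induction, finitely many sets $\pi_1(U_{\nu\circ\pi_1})$ cover a neighborhood of $y$. Finitely many such neighborhoods cover $\nu^{-1}(u_0)$. Since $\nu$ is proper and surjective, their images cover a neighborhood of $u_0$. ∎

The necessary conditions will follow from a familiar test function, as in [IS].

**Lemma 3.5.** Let $\sigma\geq 0$ be supported in $\{|y|\le A\}$, let $|\theta|=1$, and let $1/A\le c\le A$. If $G\geq 0$ is even, lower semicontinuous and nonincreasing on $[0,\infty)$, then for any $p>1$,

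$$\int G\big(2(\langle\theta,y\rangle-c)\big)\,d\sigma(y)\le C_A\|M_\sigma\|\,\|G\|_{L^p(\mathbf R)}.$$

**Proof.** Take $f(x)=G(\langle\theta,x\rangle)\mathbf 1_{\{|x|<6A\}}$, which is allowed by monotone convergence. For $|x|\le3A$ with $c\le\langle\theta,x\rangle\le2c$, choose $t=\langle\theta,x\rangle/c\in[1,2]$. Then, for $y$ in the support of $\sigma$,

$$f(x-ty)=G\big(t(c-\langle\theta,y\rangle)\big)\ge G\big(2(\langle\theta,y\rangle-c)\big).$$

So $M_\sigma f$ is at least the stated integral on a set whose measure is bounded below in terms of $A$. ∎

**Proof of Theorem 2.1.** We begin with a). Let $V$ consist of the functions $\ell\circ\Psi$, where $\ell$ is affine and $\ell(\Psi(u_0))=0$. It has dimension $d$.

Let $\pi$ be admissible for $(V,1)$, and put $J(z)=|\det\pi'(z)|$. There are affine functions $\ell_i(y)=\langle\theta_i,y\rangle-c_i$, with the $\theta_i$ linearly independent, such that

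$$\ell_i(\Psi(\pi(z)))=z^{a_i}e_i(z),\qquad e_i(0)\ne0,\qquad 0<a_1<\dots<a_d. \tag{3.7}$$

The degrees $m_i=|a_i|$ are distinct positive integers. Define

$$\psi_z(s)=\big(s^{m_1}e_1(sz),\dots,s^{m_d}e_d(sz)\big),\qquad \tfrac12\le s\le3.$$

When $z=0$, the determinant of the first $d$ derivatives of this curve is a power of $s$ times

$$\prod_i m_ie_i(0)\prod_{i<j}(m_j-m_i)\ne0.$$

So there are $r,B>0$ such that $\psi_z$ is $B$-nondegenerate for all $|z|<r$.

Decrease $r$ so that $J$ is comparable to the absolute value of a monomial on $\{|z|<2r\}$, and so that all the $e_i$ are bounded away from zero there. By the hyperplane condition and the generic injectivity of $\pi$, we may also arrange that

$$\int_{|z|<r}|z^{a_i}|^{-1/p}J(z)\,dz<\infty\qquad\text{whenever }c_i\ne0. \tag{3.8}$$

Take $U_\pi=\{|z|<r\}$. By Lemma 3.4, if $\phi$ has small support, then $\sigma$ is dominated by a constant times a finite sum of the measures

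$$\sigma_\pi=(\Psi\circ\pi)_*(\mathbf 1_{U_\pi}J\,dz).$$

It suffices to bound each $M_{\sigma_\pi}$.

Let $\mu_z$ be the image of Lebesgue measure on $[1,2]$ under $s\mapsto\Psi(\pi(sz))$. Since $J(sz)\approx J(z)$ for $1\le s\le2$, a change of variables gives

$$\sigma_\pi\le C\int_{|z|<r}\mu_z\,J(z)\,dz. \tag{3.9}$$

Suppose no coordinate of $z$ is zero. By (3.7), the linear map $y\mapsto(\langle\theta_i,y\rangle/z^{a_i})_{i\le d}$ carries the curve $s\mapsto\Psi(\pi(sz))$ to $b+\psi_z$, where $b_i=c_i/z^{a_i}$. Majorize $\mathbf 1_{[1,2]}$ by a fixed bump supported in $(1/2,3)$. After reparametrizing, (3.1) and Lemma 3.2 give

$$\|M_{\mu_z}\|\lesssim1+\sum_{i:\,c_i\ne0}|z^{a_i}|^{-1/p}.$$

By (3.8), (3.9) and Minkowski's inequality, $M_{\sigma_\pi}$ is bounded. This proves a).

For b), suppose the hyperplane condition fails for $H=\{\langle\theta,y\rangle=c\}$, where $c>0$. By the facts recalled after Definition 1.1,

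$$\sigma\{|\langle\theta,y\rangle-c|<h\}\gtrsim h^{1/p}$$

for small $h$. Apply Lemma 3.5 with

$$G=\sum_{j=1}^k2^{j/p}\,\mathbf 1_{(-2^{1-j},\,2^{1-j})}.$$

The integral is at least a constant times $k$, while $\|G\|_p\lesssim k^{1/p}$. Letting $k\to\infty$ contradicts the boundedness of $M_\sigma$. ∎

## 4. Proof of Theorem 2.2.

Put $\eta_1=\min(\eta,\gamma-1/p)$. By Lemma 3.1, it suffices to prove that

$$K_\lambda(\sigma)\lesssim\lambda^{-\eta_1/2}. \tag{4.1}$$

By (3.3) we may assume that $\lambda$ is large. We may also assume that $\phi\le1$.

Let $m=n+1$ and $E=4/\gamma$. Let $0<\epsilon<1/m$ be a small number, to be chosen at the end, and let $R$ be an integer with $\epsilon(R-1)\ge2E$. Put

$$\rho=1/\lceil\lambda^\epsilon\rceil,\qquad \kappa=\epsilon/(dR),\qquad\text{so that }\rho^{R-1}\le\lambda^{-2E}.$$

Implicit constants may depend on $\epsilon$, $R$, $A$ and the complexities below, but not on $\lambda$. The exponent $C_0$ may change from line to line, but it depends only on $n$, $d$ and $p$.

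A semialgebraic set has *complexity* at most $D$ if it is defined by at most $D$ polynomial conditions of degree at most $D$. The complexity of a map is that of its graph. We use the following standard facts [BCR].

- A set defined by a fixed first-order formula from sets of bounded complexity again has bounded complexity, whatever the values of the real parameters in the formula.
- A set of bounded complexity has boundedly many connected components.

We also use the Yomdin–Gromov lemma.

**Theorem** ([Y], [Gr]; see [Bu]). Let $Y\subset[0,1]^m$ be semialgebraic of complexity at most $D$, and let $R\ge1$. Then $Y$ is the union of the images of at most $C$ semialgebraic $C^R$ maps $g_i:(0,1)^{m_i}\to Y$, with $m_i\le m$. Each map has complexity at most $C$, and its derivatives of order at most $R$ are bounded by 1. Here $C$ depends only on $m$, $D$ and $R$.

**Reduction to a semialgebraic set.** Divide $[0,1]^n$ into $O(\lambda^{n\epsilon})$ cubes of side $\rho$. On one such cube, let $P$ and $\phi_0$ be the Taylor polynomials of degree $R-1$ of $\Psi$ and $\phi$ at its center. Let

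$$X=\{(u,z):u\text{ in the cube},\ 0<z<\min(1,\phi_0(u))\}\subset[0,1]^m.$$

We regard $P$ as a function of $(u,z)$. For $Y\subset X$, let $\sigma_Y$ be the image under $P$ of Lebesgue measure on $Y$.

The Taylor errors are $O(\rho^R)=O(\lambda^{-2E})$. By (3.3) and (3.4), replacing each piece of $\sigma$ by its $\sigma_X$ changes $K_\lambda$ by $O(\lambda^{-2})$ in total. The slab condition gives

$$\sigma_X\{|\langle\theta,y\rangle-c|\le h\}\lesssim h^\gamma\qquad\text{for }h\ge\lambda^{-E}. \tag{4.2}$$

The main step is the following lemma.

**Lemma 4.1.** For each $D$ there are $D'$ and $C$, independent of $\lambda$, with the following property. Every semialgebraic $Y\subset X$ of complexity at most $D$ has a semialgebraic subset $Y'$ of complexity at most $D'$ such that

$$|Y'|\le C\lambda^{-\kappa}|Y|+C\lambda^{-3},\qquad K_\lambda(\sigma_{Y\setminus Y'})\le C\lambda^{C_0\epsilon-\eta_1}. \tag{4.3}$$

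It is essential here that $\kappa$ and $C_0$ do not depend on $D$.

Assume Lemma 4.1 for the moment. Starting with $Y=X$, apply it $\lceil3/\kappa\rceil$ times, each time to the remaining set $Y'$. The number of steps is independent of $\lambda$, so all the complexities stay bounded. The last remaining set has measure $O(\lambda^{-3})$, and by (3.3) it contributes $O(\lambda^{-2})$. Hence

$$K_\lambda(\sigma_X)\lesssim\lambda^{C_0\epsilon-\eta_1}.$$

Summing over the cubes and taking $\epsilon$ small gives (4.1). It remains to prove Lemma 4.1.

We first need a fact about polynomials. Let $Q(w)=\sum_{|\alpha|<R}Q_\alpha w^\alpha$ be a polynomial map from $\mathbf R^m$ to $\mathbf R^d$. Define

$$\Gamma(Q)=\sum_{\alpha\ne0}Q_\alpha Q_\alpha^T,\qquad \Delta(Q)=(\det\Gamma(Q))^{1/2}.$$

Let $\mathcal C$ be the finite set of polynomial curves $c:\mathbf R\to\mathbf R^m$ of degree at most $d$, with $c(0)=0$ and all coefficients in $\{0,1,\dots,d(d+1)/2\}$. For a curve $c$ with $c(0)=0$, put

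$$W_c(Q;w)=\det\Big(\frac{d^j}{ds^j}Q(w+c(s))\Big|_{s=0}\Big)_{1\le j\le d}.$$

**Lemma 4.2.** If $\Gamma(q)$ is the identity matrix, then for all $h>0$,

$$\big|\{w\in[-\tfrac12,\tfrac12]^m:\ \max_{c\in\mathcal C}|W_c(q;w)|\le h\}\big|\le C_{m,d,R}\,h^{1/(dR)}.$$

**Proof.** We claim that the polynomial $Z_q(w)=\sum_{c\in\mathcal C}W_c(q;w)^2$ is not identically zero.

The quantity $W_c(q;w)$ depends only on the $d$-jet of $c$ at $0$. It is a polynomial of degree at most $d(d+1)/2$ in the coefficients of this jet. So if $Z_q\equiv0$, then $W_c(q;w)=0$ for every $w$ and every smooth $c$.

On the other hand, the substitution $w=(s,s^R,\dots,s^{R^{m-1}})$ sends distinct monomials of degree less than $R$ to distinct powers of $s$. The components of $q$ are linearly independent modulo constants, and they remain so after this substitution. The Wronskian of their derivatives is therefore nonzero at some point. This proves the claim.

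Modulo constants, the maps with $\Gamma(q)=\mathrm{Id}$ form a compact set. So the $L^1$ norm of $Z_q$ on the cube is bounded below. Since $Z_q$ has degree at most $2dR$, the lemma follows from the standard bound [CW]

$$|\{|Z|\le h\}|\lesssim_{m,k}(h/\|Z\|_{1})^{1/k}$$

for polynomials $Z$ of degree at most $k$ on a unit cube. ∎

**Proof of Lemma 4.1.** Apply the Yomdin–Gromov lemma to $Y$, and discard the maps with $m_i<m$, whose images are null. Put $J_i=|\det g_i'|$.

The regular preimages of a point under $g_i$ form a discrete semialgebraic set of bounded complexity, so their number is bounded. By the area formula, for measurable $I\subset(0,1)^m$,

$$\int_IJ_i\lesssim|g_i(I)|. \tag{4.4}$$

Almost every point of $Y$ has a regular preimage under some $g_i$. Select the smallest such $i$, and then the lexicographically first regular preimage. The selected points form semialgebraic sets $Z_i$ of bounded complexity. Lebesgue measure on $Y$ is exactly the sum of the images of the measures $\mathbf 1_{Z_i}J_i\,du$.

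Since there are boundedly many maps, we treat one of them and drop the index $i$. The map $F=P\circ g$ has bounded $C^R$ norm. For $u\in(0,1)^m$, let $Q_u(w)$ be the Taylor polynomial of degree $R-1$, at $w=0$, of $F(u+\rho w)-F(u)$. Call $u\in Z$ *bad* if

$$\max_{c\in\mathcal C}|W_c(Q_u;0)|<\lambda^{-\epsilon}\Delta(Q_u), \tag{4.5}$$

and *good* otherwise.

Let $Y'$ be the union, over all the maps, of the images of the bad points. Condition (4.5) involves $\lambda$ only through the real parameters $\rho$ and $\lambda^{-\epsilon}$. So $Y'$ has bounded complexity.

To prove (4.3), divide $(0,1)^m$ into $O(\lambda^{m\epsilon})$ cubes $I$ of side $\rho$. For one such cube, with center $u_I$, let $Q=Q_{u_I}$. Let $\delta^2$ be the smallest eigenvalue of $\Gamma(Q)$, so that $\delta\lesssim1$, and put $\omega_I=\int_IJ$.

The set $F(I)$ lies in a slab of width $O(\delta+\rho^R)$, whose normal is the corresponding eigenvector. By (4.2) and (4.4),

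$$\omega_I\lesssim(\delta+\lambda^{-E})^\gamma. \tag{4.6}$$

On $I$, the function $\det g'$ differs by $O(\rho^{R-1})$ from a polynomial of degree less than $R$. The supremum of such a polynomial on a cube is bounded by a constant times the average of its absolute value. Hence

$$\rho^m\sup_IJ\lesssim\omega_I+\rho^m\lambda^{-2E}. \tag{4.7}$$

If $\delta\le\lambda^{-E}$, then $\omega_I\lesssim\lambda^{-4}$. All such cubes together carry mass $O(\lambda^{-3})$. By (3.3), their contribution to both estimates in (4.3) is acceptable.

So assume $\delta>\lambda^{-E}$. Put $L=\Gamma(Q)^{1/2}$ and $q=L^{-1}Q$. Then $\Gamma(q)=\mathrm{Id}$ and $\|L^{-1}\|=1/\delta$.

Write points of $I$ as $u=u_I+\rho w$, with $w\in[-\frac12,\frac12]^m$. By Taylor's theorem, the coefficients of $L^{-1}Q_u$ differ from those of $q(w+\cdot)-q(w)$ by $O(\rho^R/\delta)=O(\lambda^{-E})$. Translation by $w$ acts on polynomials modulo constants by a bounded map with bounded inverse. Therefore

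$$\Delta(Q_u)\approx\det L,\qquad W_c(Q_u;0)=\det L\,\big(W_c(q;w)+O(\lambda^{-E})\big). \tag{4.8}$$

*The bad points.* At a bad point, (4.5) and (4.8) give $\max_c|W_c(q;w)|\lesssim\lambda^{-\epsilon}$. By Lemma 4.2, the bad points occupy a fraction $O(\lambda^{-\kappa})$ of $I$. By (4.7), the integral of $J$ over them is

$$O\big(\lambda^{-\kappa}\omega_I+\rho^m\lambda^{-2E}\big).$$

By (4.4), $\sum_I\omega_I\lesssim|Y|$. Summing over $I$ proves the first estimate in (4.3).

*The good points.* Partition the good points of $I$ according to the first $c\in\mathcal C$ that attains the maximum in (4.5). Fix $c$, and let $G$ be the corresponding set of $w$. By (4.8),

$$|W_c(q;w)|\gtrsim\lambda^{-\epsilon}\qquad(w\in G). \tag{4.9}$$

Define $a(w)=\rho^mJ(u_I+\rho w)$ on $G$, and $a(w)=0$ elsewhere. This function is semialgebraic of bounded complexity. By (4.6) and (4.7), $0\le a\lesssim\delta^\gamma$.

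We must estimate the image of $a(w)\,dw$ under $w\mapsto F(u_I+\rho w)$. We may replace this map by

$$w\mapsto F(u_I)+Q(w)=L(b+q(w)),\qquad b=L^{-1}F(u_I),\quad |b|\lesssim1/\delta.$$

Indeed, by (3.4) the resulting errors sum to $O(\lambda^{-2})$ over all cubes. Let $\mu$ be the image of $a(w)\,dw$ under $b+q$.

Let $\tau$ be a small constant times $\lambda^{-\epsilon}$. For $v\in\mathbf R^m$, let $\mu_v$ be the image of $a(v+c(s))\,ds$, $0\le s\le\tau$, under the curve

$$\psi_v(s)=b+q(v+c(s)).$$

By translation invariance of Lebesgue measure,

$$\mu=\tau^{-1}\int\mu_v\,dv, \tag{4.10}$$

and $\mu_v=0$ outside a bounded set of $v$.

Suppose $\mu_v\ne0$. Then $w_0=v+c(s_0)$ lies in $G$ for some $s_0\in[0,\tau]$. For every $s\in[0,\tau]$, the $d$-jet of $v+c$ at $s$ is within $O(\tau)$ of the $d$-jet of $w_0+c$ at $0$. Hence

$$\det\big(\psi_v'(s),\dots,\psi_v^{(d)}(s)\big)=W_c(q;w_0)+O(\tau).$$

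The derivatives of $\psi_v$ are bounded. By (4.9) and the choice of $\tau$, the curve $\psi_v$ is therefore $B$-nondegenerate on $[0,\tau]$, with $B\lesssim\lambda^\epsilon$.

The superlevel sets of $s\mapsto a(v+c(s))$ consist of boundedly many intervals. So Lemma 3.3 applies, with $\beta\lesssim1/\delta$, after dividing the amplitude by a constant times $\delta^\gamma$. Together with (3.1) and (4.10), it gives

$$K_\lambda(L_*\mu)\le K(\mu,\lambda\delta/2)\lesssim\lambda^{C_0\epsilon}\,\delta^{\gamma-1/p}(1+\lambda\delta)^{-\eta}\lesssim\lambda^{C_0\epsilon-\eta_1}.$$

The last inequality uses $\delta\lesssim1$ and $\eta_1=\min(\eta,\gamma-1/p)$.

Summing over $c\in\mathcal C$, over the $O(\lambda^{m\epsilon})$ cubes $I$, and over the maps $g_i$ proves the second estimate in (4.3). This completes the proofs of Lemma 4.1 and Theorem 2.2. ∎

## 5. Proof of Theorem 2.3.

Suppose first that $p>1/\gamma(\sigma)$. Choose $\gamma\le1$ with $1/p<\gamma<\gamma(\sigma)$. A nonnegative partition of unity writes $\sigma$ as a finite sum of measures of the form considered in Theorem 2.2. Each of them is at most $\sigma$, so it satisfies the slab condition of order $\gamma$. Hence $M_\sigma$ is bounded.

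Now suppose that $M_\sigma$ is bounded on $L^p$. We show that (1.4) holds with $\gamma=1/p$. It is enough to consider small $h$, and $c\ge0$ in a bounded range.

By compactness, there is a $c_0>0$ such that all tangent hyperplanes at points of the support of $\sigma$ have distance at least $4c_0$ from the origin. The tangential gradient of $\langle\theta,y\rangle$ vanishes only where $\theta$ is normal to the hypersurface. At such a point, $|\langle\theta,y\rangle|$ equals the distance from the origin to the tangent hyperplane. So this gradient is bounded below, uniformly in $\theta$, on the part of the support where $|\langle\theta,y\rangle|\le2c_0$.

It follows that slabs with $c\le c_0$ and $h\le c_0$ have measure $O(h)$.

For $c\ge c_0$, apply Lemma 3.5 with $G=\mathbf 1_{(-3h,3h)}$. It shows that the slab has measure $O(h^{1/p})$, uniformly in $\theta$ and $c$.

Thus $\gamma(\sigma)\ge1/p$, and so $M_\sigma$ is unbounded when $p<1/\gamma(\sigma)$. ∎
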